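\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\mc}{\mathcal}
\newcommand{\val}{\mathrm{val}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\pay}{\mathrm{pay}}
\newcommand{\sel}{\mathrm{sel}}
\newcommand{\ret}{\mathrm{ret}}
\newcommand{\Law}{\mathrm{Law}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\F}{\mathbf F}
\newcommand{\eps}{\epsilon}

\title{Polynomially Many Repetitions Suffice\\ for All Three-Player Games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\mc G$ be any $3$-player game with $M$ question tuples, answer length $s$, and value at most $1-\eps$. We prove that
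\[ \val(\mc G^{\otimes n})\le \frac{6Ms}{\eps^2n^{c}}, \]
where $c>0$ is an absolute constant. Thus the number of repetitions needed to make the value small is polynomial in the size of the game. The same bound holds for the probability of winning a $\val(\mc G)+\eps$ fraction of the coordinates. Nothing is assumed about the query distribution or the predicate.

Exponential decay was recently proved for every fixed multiplayer game, at a rate that depends on the game. To our knowledge, no polynomial bound on the number of repetitions was known for general $3$-player games. Our proof uses neither Ramsey theory nor an inverse theorem.
\end{abstract}

\section{Introduction}

A $k$-player game $\mc G=(\mc X,\mc A,Q,V)$ is given by finite sets $\mc X=\mc X^1\times\dots\times\mc X^k$ and $\mc A=\mc A^1\times\dots\times\mc A^k$, a distribution $Q$ on $\mc X$, and a predicate $V:\mc X\times\mc A\to\{0,1\}$. A question $q\sim Q$ is drawn, and player $j$, who sees only $q^j$, picks $a^j\in\mc A^j$. The players win if $V(q,a)=1$. Their best winning probability is $\val(\mc G)$. In the repeated game $\mc G^{\otimes n}$ they receive $n$ independent questions at once and must win all $n$ coordinates. Throughout, we write
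\[ \Sigma=\mathrm{supp}(Q),\qquad M=|\Sigma|,\qquad s=\max\{1,\log_2|\mc A|\}. \]

Parallel repetition is a method of error reduction, so one wants to know how many repetitions bring the value from $1-\eps$ down to, say, $0.01$. For two players, Raz's theorem \cite{Raz98,Hol09} shows that $\mathrm{poly}(s/\eps)$ repetitions are enough, and Rao \cite{Rao11} proved the corresponding concentration bound. The dependence on $s$ cannot be removed \cite{FV02}.

For three or more players, the only general result for three decades was that of Verbitsky \cite{V96}, which rests on the density Hales--Jewett theorem. Better bounds were found for connected games \cite{DHVY17}, for $3$-player games with binary questions \cite{GHMRZ22,GMRZ22}, for games on the GHZ support \cite{LLM26}, and for XOR games \cite{BM26}. Our starting point is the work of Bhangale, Braverman, Khot, Liu, Minzer and Mittal \cite{BBKLMM25}. Using CSP inverse theorems, they obtained decay $1/\log\cdots\log n$ for a class containing all pairwise-connected $3$-player games.

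Very recently, Gemini \cite{Gem26} proved that $\val(\mc G^{\otimes n})\le e^{-c(\mc G)n}$, with $c(\mc G)>0$, for every multiplayer game of value less than one. This settles the asymptotics for a fixed game. However, the bound says little until $n$ is about $1/c(\mc G)$. The proof in Mittal's exposition \cite{Mit26} iterates the Hales--Jewett theorem once for every question of every player. According to that exposition, through which we know the work, \cite{Gem26} obtains better constants without Hales--Jewett, and shows that for $k\ge4$ the quantity $1/c(\mc G)$ must in general grow at least polynomially with the number of questions. We are not aware of a polynomial upper bound for general games, for any $k\ge3$.

\subsection{Our Results}

We prove a polynomial bound on the number of repetitions for three players.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that for every $3$-player game $\mc G$, every $\eps\in(0,1)$, every $n$, and every strategy for $\mc G^{\otimes n}$,
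\[ \Pr\big[\text{at least }(\val(\mc G)+\eps)n\text{ coordinates are won}\big]\le\frac{6Ms}{\eps^2n^c}. \]
In particular, if $\val(\mc G)\le1-\eps$, then $\mathrm{poly}(M,s,1/\eps,1/\gamma)$ repetitions reduce the value to $\gamma$.
\end{theorem}

The theorem follows from a statement about conditioning. A \emph{tagged strategy} consists of answer functions $a_i^j:(\mc X^j)^n\to\mc A^j$, for $i\in[n]$, together with one more function $h^j$ on $(\mc X^j)^n$ for each player, called the \emph{tag}. A \emph{test} is any function $g$ from triples of tags to $[0,1]$. Given a test, define
\[ \pay(q,b,a)=g(b)\big(V(q,a)-\val(\mc G)\big),\qquad
\adv=\E_{i\in[n],\,X\sim Q^n}\pay\big(X_i,h(X),a_i(X)\big). \]
The advantage $\adv$ measures how much passing the test helps the players in a typical coordinate.

\begin{theorem}\label{thm:cond}
There is an absolute constant $C$ with the following property. Let $\mc G$ be a $3$-player game, $\eps\in(0,1)$, $\ell\ge1$, and $n\ge(2Ms\ell/\eps)^C$. Then $\adv\le\eps$ for every test and every tagged strategy whose tags take at most $2^\ell$ values each.
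\end{theorem}

The test need not be a product event. It can be a union of exponentially many of them, and the dependence on $\ell$ is still polynomial.

\begin{remark}
The decay in Theorem~\ref{thm:main} is polynomial in $n$, so for a fixed game and large enough $n$ the bound of \cite{Gem26} on the value is smaller. Our contribution is the dependence on the game. We do not prove the common strengthening $\exp(-n/\mathrm{poly}(M,s,1/\eps))$, and we do not treat general games with four or more players.
\end{remark}

\subsection{Special Cases}

\paragraph{Pairwise-connected games.} For three players, Theorem~\ref{thm:main} replaces the iterated logarithm of \cite{BBKLMM25} by a fixed power of $n$. It also removes the connectivity assumption and makes the dependence on the game polynomial.

\paragraph{The random $3$-CNF game.} In this example \cite{GHMRZ22,BBKLMM25}, a formula on $d$ variables gives $M\le d^3$ and $s=3$. Whenever the value is bounded away from one, $\mathrm{poly}(d)$ repetitions bring it below $1/d$, at any clause density.

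\paragraph{More players.} Merging players cannot decrease the value of the repeated game. Hence the bound on $\val(\mc G^{\otimes n})$ holds for every $k$-player game whose value is still at most $1-\eps$ after the players are merged into three groups.

\subsection{Organization}

Section~\ref{sec:overview} outlines the proof, and Section~\ref{sec:prelim} contains two probabilistic lemmas. Sections~\ref{sec:decode} and~\ref{sec:split} turn an arbitrary strategy into a structured one. Section~\ref{sec:final} uses this structure to prove both theorems.

\section{Overview}\label{sec:overview}

\subsection{The Obstacle}

As in \cite{FK00,Raz98,Hol09,BBKLMM25}, we embed one copy of the game in a random coordinate $i$. The players want to fill in the other coordinates so that their tags do not depend on the real question $q$. Once this is done, the test is decided by shared randomness and cannot help them.

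Suppose that the tags record the sum of an Abelian embedding over all coordinates. The other coordinates must then cancel the contribution of $q$. The generalized restrictions of \cite{BBKLMM25} do this by repeating $q$ until the sum returns near zero. With many embeddings this can take exponentially many copies. We instead simulate a \emph{negative} copy of $q$. The players never hold a tuple of question strings with this effect. They only predict what they would answer on one.

\subsection{Obtaining Structure}

First we replace each player's functions by a smoothed best response. On a small random region, each player's output can then be decoded from short messages of the other two. The sampling behind this is in the spirit of Croot and Sisask \cite{CS10}.

We divide the region into a few \emph{slots} and three large \emph{sources}, where source $j$ varies without player $j$ noticing. A change in the slots that player $j$ does not notice can be cancelled by reparametrizing source $j$. Composing these reparametrizations along closed walks in $\Sigma$ gives maps $\theta(\xi)$, one for each content $\xi$ of the slots. The key fact is that maps coming from disjoint sets of slots approximately multiply. It follows that any set of slots affects the outputs only through a short summary. This \emph{splitting} property takes the place of the product functions that \cite{BKLM24} obtain through the path trick and the swap norm.

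\subsection{Playing a Single Copy}

Since summaries are short, there are sets of slots $S,S'$ such that writing $q$ on $S$ and in coordinate $i$ has the same effect on the tags as writing $q$ on $S'$. The first string has the answers we want. The second hides $q$ among many random slots, so any short statistic of it is almost independent of $q$ and can be sampled publicly. We find one such statistic from which each player can predict their own answer on the first string. This uses the chain rule for entropy, as in correlation rounding \cite{RT12}.

\section{Preliminaries}\label{sec:prelim}

Superscripts denote players and subscripts denote coordinates. A function or random variable has \emph{length} at most $\lambda$ if it takes values in a fixed set of size at most $2^\lambda$. We write $\Delta$ for total variation distance and $\Ent$ for entropy in bits. All constants in $O(\cdot)$ and $\mathrm{poly}(\cdot)$ are absolute. We assume that every element of $\mc X^j$ occurs in $\Sigma$.

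\subsection{Overwriting Random Coordinates}

The following is a variant of the basic lemma on conditioned product distributions in \cite{Raz98,Hol09}.

\begin{lemma}\label{lem:over}
Let $\nu$ be a distribution on a finite set, with all probabilities at least $p$, and let $\pi$ be a map on this set. Let $X\sim\nu^m$, and let $G=G(X)$ have length at most $\lambda$. Fix letters $\xi_1,\dots,\xi_r$, where $r\le m/2$. Choose distinct positions $k_1,\dots,k_r$ uniformly. Obtain $Y$ from an independent copy of $\pi(X)$ by writing $\pi(\xi_t)$ in position $k_t$ for each $t$. Then
\[ \E\,\Delta\Big(\Law\big(G\mid\pi(X)=Y,\ X_{k_t}=\xi_t\ \forall t\big),\ \Law\big(G\mid\pi(X)=Y\big)\Big)\le\frac rp\sqrt{\frac\lambda m}. \]
\end{lemma}

\begin{proof}
Add the conditions $X_{k_t}=\xi_t$ one at a time. For step $t$, fix all positions other than $k_t$. Condition on $X_{k_u}=\xi_u$ for $u<t$, and on $\pi(X_{k_u})=\pi(\xi_u)$ for $u>t$. The remaining coordinates, of which there are at least $m/2$, are independent given $\pi(X)$. Therefore $\sum_kI(G;X_k\mid\pi(X))\le\lambda$, where the sum is over these coordinates. For a uniform $k$ among them, Pinsker's inequality gives
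\[ \E\,\Delta\big(\Law(G\mid\pi(X),X_k),\ \Law(G\mid\pi(X))\big)\le\sqrt{\lambda/m}. \]
The expected change in step $t$ is this expectation conditioned on $X_k=\xi_t$. That conditioning costs a factor of at most $1/p$.
\end{proof}

Unless $\pi$ is specified, we take it to be constant. By conditioning, the lemma applies to a random function $G$ that is independent of the positions. It therefore also applies to fixed positions when the law of the function $G$ is invariant under permutations of the coordinates.

\subsection{Stable Selection}

We use the exponential mechanism \cite{MT07}, sampled with exponential clocks. Let $B$ be a finite set, let $\beta>0$, and let $(e_b)_{b\in B}$ be independent exponential variables of mean one. For $w:B\to\mathbb R$, let $\sel(w)$ be the element $b$ minimizing $e_b\,e^{-\beta w(b)}$.

\begin{lemma}\label{lem:sel}
Fix $w$. Then $\E\,w(\sel(w))\ge\max w-\ln|B|/\beta$. Moreover, with probability at least $1-2\beta\gamma$, every $w'$ with $\|w'-w\|_\infty\le\gamma$ satisfies $\sel(w')=\sel(w)$.
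\end{lemma}

\begin{proof}
View the quantities being minimized as ringing times of clocks with rates $e^{\beta w(b)}$. The first clock to ring has law proportional to these rates. This law maximizes the mean of $w$ plus $1/\beta$ times the entropy in nats, which proves the first claim.

Let $R$ be the total rate and $t$ the first ringing time. The wait for the second ring is exponential with rate at most $R$. So the second ring comes after time $e^{2\beta\gamma}t$ with probability at least
\[ \E\, e^{-Rt(e^{2\beta\gamma}-1)}=e^{-2\beta\gamma}\ge1-2\beta\gamma. \]
In that case, passing to $w'$ cannot change which clock rings first.
\end{proof}

\subsection{Standing Assumptions}\label{sec:standing}

A \emph{$j$-step} is a pair $q,q'\in\Sigma$ with $q^j=q'^j$; we allow $q=q'$. We call $\Sigma$ \emph{linked} if any two of its elements are joined by a sequence of steps. This is much weaker than pairwise connectivity, and every game decomposes into linked ones.

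Until Section~\ref{sec:finish}, we fix a $3$-player game, a test, and an integer $K\ge2$ such that:
\begin{enumerate}
\item $\Sigma$ is linked;
\item $Q(q)\ge1/K$ for all $q\in\Sigma$, so that $M\le K$;
\item each player's tag, and each player's answer in one coordinate, has length at most $K$.
\end{enumerate}
We also fix a question $q_*\in\Sigma$.

\section{Decodable Strategies}\label{sec:decode}

For a tagged strategy and a coordinate $i$, the \emph{table} of player $j$ lists the tag and the $i$th answer for every possible question in coordinate $i$:
\[ t_i^j(x_{-i})=\big((h^j,a_i^j)(x,x_{-i})\big)_{x\in\mc X^j}. \]

\begin{lemma}\label{lem:decode}
Every tagged strategy can be replaced by a random tagged strategy, losing at most $1/K$ in expected advantage, for which the following holds.

For every $\eta\in(0,1)$ there is $\lambda\le\mathrm{poly}(K/\eta)$ with the following property. Let $m\ge1$ and $n\ge\mathrm{poly}(Km/\eta)$. Choose a uniform $m$-set $Z\subseteq[n]$, a uniform $i\in Z$, and $X\sim Q^n$.
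\begin{enumerate}
\item From the strategy, $Z$, $X_{\overline Z}$ and fresh randomness, one can generate message functions $\mu^j:(\mc X^j)^Z\to\{0,1\}^\lambda$ and decoders $\Phi^j$ such that, for each $j$,
\[ \Pr\Big[h^j(X^j)\ne\Phi^j\big((\mu^k(X_Z^k))_{k\ne j}\big)\Big]\le\eta. \]
\item If the generation may also use $i$, the same holds for the tables $t_i^j(X^j_{-i})$, with message functions on $(\mc X^j)^{Z\setminus\{i\}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We replace the functions of the three players in turn. We describe the replacement for player 1. Holding the other players' current functions fixed, put
\begin{align*}
w_k(x;b,a)&=\E\big[\pay\big(X_k,(b,h^2,h^3),(a,a_k^2,a_k^3)\big)\ \big|\ X^1=x\big],\\
w(x;b)&=\E_{k\in[n]}\max_a w_k(x;b,a).
\end{align*}
Take $\beta=6K^2$ and two fresh families of clocks, one for tags and one for answers. Define
\[ h^1(x)=\sel\big(w(x;\cdot)\big),\qquad a_k^1(x)=\sel\big(w_k(x;h^1(x),\cdot)\big). \]
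Exact maximization would not decrease the advantage. By Lemma~\ref{lem:sel}, the expected loss is therefore at most $2K/\beta=1/(3K)$.

The decoder for player 1 will use the functions of players 2 and 3 as they were at the time of this replacement. So later replacements do not affect it.

\emph{Estimating $w_k$.} Let $D\subseteq[n]\setminus\{k\}$. Draw $N$ independent samples from the law of $X_{\overline D}$ given $X^1_{\overline D}$, and complete each with $X_D$. Estimate $w_k(X^1;\cdot,\cdot)$ by the average payoff on these $N$ strings. Once the samples are fixed, the estimate needs only the values of $(h^j,a_k^j)$ on the strings, for $j=2,3$. For each $j$ these values form a function of $X_D^j$ of length at most $2KN$.

Suppose that, given $k$, the set $D$ is uniform of some fixed size at most $m$. Then the expected error of the estimate in the supremum norm is
\[ O\big(\sqrt{K/N}+mK\sqrt{K/n}\big). \]
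The first term is the sampling error, by Hoeffding's inequality and a union bound over $(b,a)$. The second is the effect of conditioning on $X_D$ in addition to $X^1$. To bound it, fix $X_k$ and apply Lemma~\ref{lem:over} with $\pi(q)=q^1$ and $G=(h^2,h^3,a_k^2,a_k^3)$, averaging over letters $\xi$ drawn from $Q$.

\emph{Decoding the tag.} Draw $N$ independent uniform indices $k\in\overline Z$, and estimate each $w_k$ with $D=Z$. Maximizing over $a$ and averaging over the indices gives an estimate of $w(X^1;\cdot)$. The additional expected error is $O(\sqrt{K/N}+m/n)$.

Given $\gamma>0$, we can thus make all expected errors at most $\gamma^2$ by taking $N=\mathrm{poly}(K/\gamma)$ and $n\ge\mathrm{poly}(Km/\gamma)$. The decoder applies $\sel$ to the estimate. By Markov's inequality and Lemma~\ref{lem:sel}, it fails with probability at most $\gamma+2\beta\gamma=O(K^2\gamma)$.

\emph{Decoding the table.} Once $h^1$ is known, $a_i^1$ is decoded in the same way from the estimate of $w_i$ with $D=Z\setminus\{i\}$. For each $x\in\mc X^1$, pick $q\in\Sigma$ with $q^1=x$, and run both procedures with $X_i$ set to $q$. The messages are then functions on $Z\setminus\{i\}$. Setting $X_i=q$ multiplies the failure probability by at most $K$, and there are at most $K$ entries. The total failure probability is $O(K^4\gamma)$.

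Choose $\gamma$ to make this at most $\eta$. Finally, let $\mu^j$ concatenate everything that the other two decoders need from player $j$.
\end{proof}

\section{Sources, Transports, and Splitting}\label{sec:split}

We now pass to a strategy on \emph{slots} $0,1,\dots,r$, in which only slot $0$ is answered. A \emph{content} assigns an element of $\Sigma$ to each slot. We write $(q,\xi)$ for the content with $q$ in slot $0$ and $\xi$ in slots $[r]$. For a set $P$ of slots, $\xi|_P$ agrees with $\xi$ on $P$ and equals $q_*$ elsewhere. The constant content $q_*$ is denoted by $*$.

\begin{proposition}\label{prop:split}
For every $\delta\in(0,1)$ there is an integer $\Lambda\le\mathrm{poly}(K/\delta)$ with the following property. Let $r\ge1$ and $n\ge\mathrm{poly}(Kr/\delta)$, and consider a tagged strategy with advantage $\adv$. Then there is a random tuple of functions $\F=(H,A,\alpha,\alpha',\Psi,\Psi')$, where $H$ and $A$ map contents to triples of tags and of answers, and $\alpha,\alpha'$ have length at most $\Lambda$, such that:
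\begin{enumerate}
\item \textup{(Locality)} $H^j(\xi)$ and $A^j(\xi)$ depend only on $\xi^j$.
\item \textup{(Payoff)} For every map $q\mapsto\xi_q\in\Sigma^{[r]}$,
\[ \E_{\F,\,q\sim Q}\pay\big(q,H(q,\xi_q),A(q,\xi_q)\big)\ge\adv-1/K-\delta. \]
\item \textup{(Tags split)} For every content $\xi$ and partition $\{0,\dots,r\}=P\sqcup J$,
\[ \Pr\big[H(\xi)\ne\Psi(\xi|_P,\alpha(\xi|_J))\big]\le\delta. \]
\item \textup{(Answers split)} For every $q\in\Sigma$, $\xi\in\Sigma^{[r]}$ and partition $[r]=P\sqcup J$,
\[ \Pr\big[A(q,\xi)\ne\Psi'(q,\xi|_P,\alpha'(\xi|_J))\big]\le\delta. \]
\item \textup{(Symmetry)} The law of $\F$ is invariant under permutations of the slots $[r]$. The law of $\alpha$ is invariant under permutations of all the slots $\{0,\dots,r\}$.
\end{enumerate}
\end{proposition}

It is essential that $\Lambda$ does not depend on $r$. The rest of this section proves the proposition. Let $\eta$ be a small constant multiple of $\delta/K^4$, and apply Lemma~\ref{lem:decode} with this $\eta$ and with $m=r+1+3d$. Here $d=\mathrm{poly}(Kr/\eta)$ is large enough that each use of Lemma~\ref{lem:over} in this section has error at most $\eta/2$.

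\subsection{Three Sources}

Place slot $0$ at $i$, and place the other slots at distinct uniform positions of $Z\setminus\{i\}$. Partition the rest of $Z$ uniformly into sets $D_1,D_2,D_3$ of size $d$. Sample $X_{\overline Z}$, and for each $j$ sample player $j$'s part of $X_{D_j}$. Represent the conditional law of $X_{D_j}$ as a step function of a uniform variable $\omega_j\in[0,1]$, which we call \emph{source $j$}.

A content $\xi$ and a point $\omega\in[0,1]^3$ now determine a string $X(\xi,\omega)\in\Sigma^n$. Player $j$'s part of it depends only on $\xi^j$ and on the other two sources $\omega_{-j}$.

Sample also a uniform reference point $\bar\omega\in[0,1]^3$, and the messages and decoders of Lemma~\ref{lem:decode}. All the randomness so far is called the \emph{setup}; it does not include $\omega$. Probabilities below are over the setup and a uniform $\omega$, with contents held fixed.

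We study two families of functions $f_\xi(\omega)=(f^1_\xi,f^2_\xi,f^3_\xi)(\omega)$:
\begin{itemize}
\item the \emph{tag system} $f_\xi(\omega)=h(X(\xi,\omega))$, on slots $\{0,\dots,r\}$;
\item the \emph{table system} $f_\xi(\omega)=t_i(X(\xi,\omega))$, on slots $[r]$.
\end{itemize}
Until Section~\ref{sec:assemble}, everything applies to either system, with its own messages and decoders.

Let $\rho_j(\xi,\omega_j)$ be the triple of messages on the string $X(\xi,\omega_j,\bar\omega_{-j})$. Its $k$th entry $\rho_j^k$ depends on $\xi$ only through $\xi^k$.

\begin{lemma}\label{lem:sources}
\begin{enumerate}
\item For every $\xi$ and $\{j,k,l\}=\{1,2,3\}$, except with probability $2\eta$,
\begin{equation}\label{eq:decode}
f^l_\xi(\omega)=\Phi^l\big(\rho_k^j(\xi,\omega_k),\,\rho_j^k(\xi,\omega_j)\big).
\end{equation}
\item If $\xi^j=\xi'^j$, then the laws of $\rho_j(\xi,\omega_j)$ and $\rho_j(\xi',\omega_j)$ given the setup have expected distance at most $\eta$.
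\end{enumerate}
\end{lemma}

\begin{proof}
Player $l$ does not see source $l$, and likewise for $j$ and $k$. Hence \eqref{eq:decode} says exactly that decoding succeeds on $X(\xi,\omega_j,\omega_k,\bar\omega_l)$. On the domain of the messages, this is a $Q$-random string overwritten at uniform positions, and the messages and decoders are independent of those positions. The first item follows from Lemma~\ref{lem:decode} and from Lemma~\ref{lem:over}, applied to the indicator of failure.

For the second item, let $U$ consist of $D_j$ and the slots of the system. Fix the set $U$ and the string outside it. The triple of messages is then a function of $X_U$, and the slots are uniformly placed in $U$. Apply Lemma~\ref{lem:over} with $\pi(q)=q^j$. Both laws are within expected distance $\eta/2$ of the law obtained by conditioning only on player $j$'s part of $X_U$.
\end{proof}

\subsection{Transports}

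A \emph{gauge} is a triple $T=(T_1,T_2,T_3)$ of measure-preserving maps of $[0,1]$, acting on the three sources separately. It may depend on the setup. Its \emph{error from $\xi$ to $\xi'$} is
\[ \Pr[f_{\xi'}(T\omega)\ne f_\xi(\omega)]. \]
Errors are subadditive under composition.

Let $u,u'$ be random variables that are each uniform on $[0,1]$ given the setup, and are coupled arbitrarily. With fresh uniform $\omega_{-j}$, put
\[ d_{j,\xi}(u,u')=\Pr\big[f_\xi(u,\omega_{-j})\ne f_\xi(u',\omega_{-j})\big]. \]
For gauges put $d_\xi(T,T')=\sum_jd_{j,\xi}(T_j\omega_j,T'_j\omega_j)$. These distances satisfy the triangle inequality, and $d_\xi$ is unchanged when a common gauge is applied first.

We need two more facts. If $T$ has error $e$ from $\xi$ to $\xi'$, then
\begin{equation}\label{eq:iso}
\big|d_{j,\xi'}(T_ju,T_ju')-d_{j,\xi}(u,u')\big|\le2e.
\end{equation}
Indeed, in the first distance we may apply $T$ to the other two sources as well, and each of the two points being compared is uniform. Next, if three pairs $(u_j,u_j')$ are independent given the setup, then changing one source at a time gives
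\begin{equation}\label{eq:hybrid}
\Pr[f_\xi(u_1,u_2,u_3)\ne f_\xi(u'_1,u'_2,u'_3)]\le\sum_jd_{j,\xi}(u_j,u'_j).
\end{equation}

\begin{definition}
A $j$-step between contents is a pair $\xi,\xi'$ with $\xi^j=\xi'^j$. A \emph{transport} along it is a gauge that acts only on source $j$ and has error at most $9\eta$ from $\xi$ to $\xi'$.
\end{definition}

Transports exist. By Lemma~\ref{lem:sources}, an optimal coupling gives an interval exchange $T_j$ such that
\begin{equation}\label{eq:match}
\rho_j(\xi',T_j\omega_j)=\rho_j(\xi,\omega_j)
\end{equation}
except with probability $\eta$. Player $j$'s output is unchanged. For each of the other two players, both arguments in \eqref{eq:decode} are unchanged whenever \eqref{eq:match} holds. The error is thus at most $\eta+4\cdot2\eta$. We choose $T_j$ by a fixed rule from the two step functions in \eqref{eq:match}, and call the result the \emph{canonical} transport.

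Transports are also nearly unique. If $T,T'$ act only on source $j$ and have errors $e,e'$ from $\xi$ to $\xi'$, then
\begin{equation}\label{eq:unique}
d_{\xi'}(T,T')\le e+e'.
\end{equation}

The next lemma uses that there are only three players, through the form of \eqref{eq:decode}.

\begin{lemma}[Squares commute]\label{lem:square}
Let $\xi_{00}\to\xi_{10}$ be a $j$-step and $\xi_{00}\to\xi_{01}$ a $k$-step, changing disjoint sets of slots. Let $\xi_{11}$ result from making both changes. For any transports along the four sides, the two composite gauges from $\xi_{00}$ to $\xi_{11}$ are at distance $O(\eta)$ in $d_{\xi_{11}}$.
\end{lemma}

\begin{proof}
If $j=k$, use \eqref{eq:unique}. Otherwise let $l$ be the third player. Let $T$ and $T'$ be the canonical transports along $\xi_{00}\to\xi_{10}$ and $\xi_{00}\to\xi_{01}$.

We claim that $T$ is also a transport along $\xi_{01}\to\xi_{11}$. Player $j$ notices neither this step nor source $j$. For player $k$ we have $\xi_{01}^k=\xi_{00}^k$ and $\xi_{11}^k=\xi_{10}^k$, so the comparison is the same as before. These two equalities also show that \eqref{eq:match} for the original step implies
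\[ \rho_j^k(\xi_{11},T_j\omega_j)=\rho_j^k(\xi_{01},\omega_j). \]
Since $\rho_k^j$ is unchanged by a $j$-step, \eqref{eq:decode} handles player $l$. The total error is again at most $9\eta$.

Symmetrically, $T'$ is a transport along $\xi_{10}\to\xi_{11}$. They act on different sources, so $TT'=T'T$. By \eqref{eq:unique} and \eqref{eq:iso}, any other choice of transports changes each composite by $O(\eta)$.
\end{proof}

A walk in $\Sigma$ has \emph{schedule} $(j_1,\dots,j_N)$ if its $t$th step is a $j_t$-step for each $t$.

\begin{lemma}[Reordering]\label{lem:reorder}
Give each slot a walk, all with the same schedule of length $N=O(K)$, and partition the slots into $P$ and $J$. Consider the path of contents that moves all slots together, and the path that first completes the walks in $J$ and then those in $P$. For any transports along these paths, the composite gauges are at distance $O(K^3\eta)$ in $d_\xi$, where $\xi$ is the common endpoint.
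\end{lemma}

\begin{proof}
Using \eqref{eq:unique}, replace each simultaneous step by a step on $J$ followed by a step on $P$. Then sort the steps with at most $N^2$ uses of Lemma~\ref{lem:square}. Finally, use \eqref{eq:unique} to pass to the given transports.

Each of these $O(N^2)$ modifications changes a segment of at most two steps by $O(\eta)$, measured at the end of the segment. The gauge preceding the segment does not affect this distance. By \eqref{eq:iso}, the gauge following it adds $O(N\eta)$.
\end{proof}

\subsection{Splitting}

For each $j$, call two questions \emph{$j$-equivalent} if they are joined by steps of the two types other than $j$. Let $\phi_j(q)$ be a fixed representative of the class of $q$, with $\phi_j(q_*)=q_*$. Either player $k\ne j$ can compute $\phi_j(q)$ from $q^k$. These are exactly the players who see source $j$.

For each $j$ and $q$, choose a closed walk with three legs,
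\[ q_*\longrightarrow\phi_j(q)\longrightarrow q\longrightarrow q_*. \]
For a given $j$, the first leg depends only on $\phi_j(q)$. The third leg does not depend on $j$. Both follow the schedule $1,2,3,1,2,3,\dots$ of length $3M$, which is possible because $\Sigma$ is linked. The second leg has length $2M$ and alternates between the two types other than $j$. For $q=q_*$ all legs are constant.

Given a content $\xi$, run these walks in all slots together, and compose canonical transports. Let $\sigma_j(\xi)$ be the $j$th component of the gauge along the first leg of the $j$th walk. It depends on $\xi$ only through $\phi_j(\xi)$. Let $\ret(\xi)$ be the gauge along the third leg. Define the gauges
\[ \sigma(\xi)=\big(\sigma_1(\xi),\sigma_2(\xi),\sigma_3(\xi)\big),\qquad\theta(\xi)=\ret(\xi)\,\sigma(\xi). \]
The second leg of the $j$th walk does not move source $j$. Hence $\theta_j(\xi)$ is the $j$th component of the gauge along the whole $j$th closed walk. That gauge has error $O(K\eta)$ from $*$ to $*$.

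\begin{lemma}\label{lem:split}
Let $\alpha(\xi;\omega)=\big(\rho_j(*,\theta_j(\xi)\omega_j)\big)_{j=1}^3$, which has length at most $9\lambda$. There is a function $\Psi$, determined by the setup, such that for every $\xi$ and every partition $P\sqcup J$ of the slots,
\[ \Pr\big[f_\xi(\sigma(\xi)\omega)\ne\Psi\big(\xi|_P,\alpha(\xi|_J;\omega)\big)\big]=O(K^3\eta). \]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:reorder} to the $j$th closed walk and take $j$th components, for each $j$. This gives
\[ d_*\big(\theta(\xi),\ \theta(\xi|_P)\,\theta(\xi|_J)\big)=O(K^3\eta). \]
The gauge $\ret(\xi)$ has error $O(K\eta)$ from $\xi$ to $*$. Together with \eqref{eq:hybrid}, this shows that, except with probability $O(K^3\eta)$,
\begin{equation}\label{eq:mult}
f_\xi(\sigma(\xi)\omega)=f_*(\theta(\xi)\omega)=f_*\big(\theta(\xi|_P)\,\theta(\xi|_J)\,\omega\big).
\end{equation}

Now fix a content $\zeta$ and let $u\in[0,1]^3$ be uniform. Independently for each $j$, resample $u_j$ conditioned on $\rho_j(*,u_j)$, obtaining $u_j'$. By \eqref{eq:decode}, $d_{j,*}(u_j,u_j')\le8\eta$. By \eqref{eq:iso}, this distance is still $O(K\eta)$ after applying $\theta_j(\zeta)$. By \eqref{eq:hybrid},
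\[ \Pr[f_*(\theta(\zeta)u)\ne f_*(\theta(\zeta)u')]=O(K\eta). \]
Let $\Psi(\zeta,\cdot)$ be the most likely value of $f_*(\theta(\zeta)u)$ given the setup and $(\rho_j(*,u_j))_j$, with ties broken in a fixed order. It predicts at least as well as $f_*(\theta(\zeta)u')$ does, so it errs with probability $O(K\eta)$. Take $\zeta=\xi|_P$ and the uniform point $u=\theta(\xi|_J)\omega$, and substitute in \eqref{eq:mult}.
\end{proof}

\subsection{Combining the Two Systems}\label{sec:assemble}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
Write $\sigma^{\rm tag}$ and $\sigma^{\rm tab}$ for the gauges $\sigma$ of the two systems. Sample the setup and one uniform $\omega$. Put $\omega^{(q)}=\sigma^{\rm tag}(q,*)\,\omega$, and define
\begin{align*}
H(q,\xi)&=h\Big(X\big((q,\xi),\ \sigma^{\rm tag}(q,\xi)\,\omega\big)\Big),\\
\big(\widehat H(q,\xi),A(q,\xi)\big)&=(h,a_i)\Big(X\big((q,\xi),\ \sigma^{\rm tab}(\xi)\,\omega^{(q)}\big)\Big).
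\end{align*}

\emph{Locality.} Player $k$ sees only the sources $j\ne k$. The maps applied to source $j$ depend only on $\phi_j(q,\xi)$, which player $k$ knows.

\emph{Splitting.} Item 3 is Lemma~\ref{lem:split} for the tag system. For item 4, note that $\omega^{(q)}$ is uniform given the setup, and that $A(q,\xi)$ can be read from the tables at the point $\sigma^{\rm tab}(\xi)\omega^{(q)}$. Apply Lemma~\ref{lem:split} to the table system, and let $\alpha'(\xi)$ list its summaries $\alpha(\xi;\omega^{(q)})$ for all $q\in\Sigma$. We may take $\Lambda=9K\lambda$.

\emph{Payoff.} We first show that $H(q,\xi)=\widehat H(q,\xi)$ except with probability $O(K^3\eta)$. The tables contain the tags for every letter in slot $0$. So a transport of the table system is also a transport of the tag system, with slot $0$ held at any fixed letter. Consequently,
\[ \sigma_j^{\rm tab}(\xi)\,\sigma_j^{\rm tag}(q,*) \]
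is the $j$th component of a composite of tag transports along the first leg of the $j$th walk, with slot $0$ moved first. By Lemma~\ref{lem:reorder}, it is within $O(K^3\eta)$ of $\sigma_j^{\rm tag}(q,\xi)$ in the distance $d_{j,\phi_j(q,\xi)}$ of the tag system. The gauge along the second leg fixes source $j$, so \eqref{eq:iso} gives the same bound in $d_{j,(q,\xi)}$. Now apply \eqref{eq:hybrid}.

The point $\sigma^{\rm tab}(\xi)\omega^{(q)}$ is uniform given the setup. Hence the string defining $(\widehat H,A)(q,\xi)$ is a $Q$-random string with $q$ in the uniform coordinate $i$, and with $\xi$ written in $r$ uniform positions of $Z\setminus\{i\}$. By Lemma~\ref{lem:over}, the law of $(\widehat H,A)(q,\xi)$ is within $\eta$ of the law of $(h,a_i)$ given $X_i=q$. This holds for every $q$ and $\xi$. Averaging over $q$, and including the loss $1/K$ from Lemma~\ref{lem:decode}, gives item 2.

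\emph{Symmetry.} The slots are placed in a uniformly random order. Messages, canonical transports and predictors depend on the positions that letters occupy, and not on the names of the slots. The table system singles out slot $0$ only. The tag system singles out no slot, because its messages are generated without using $i$.
\end{proof}

\section{Parallel Repetition for All Three-Player Games}\label{sec:final}

\begin{proposition}\label{prop:core}
Under the assumptions of Section~\ref{sec:standing}, if $n\ge\mathrm{poly}(K)$, then every tagged strategy satisfies $\adv\le4/K$.
\end{proposition}

We prove this first, and deduce the theorems in Section~\ref{sec:finish}. Choose $\delta=1/\mathrm{poly}(K)$ so that
\[ \delta\le\frac1{9K}\qquad\text{and}\qquad h_2(\delta)+\delta K\le\frac1{6K}, \]
where $h_2$ is the binary entropy function. Take $\Lambda$ from Proposition~\ref{prop:split}, and set
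\[ L=6K\Lambda,\qquad N_1=\lceil16K\Lambda/\delta^2\rceil,\qquad N_2=\lceil3K^3LN_1^2/\delta^2\rceil,\qquad r=LN_1+N_2. \]
All of these are polynomial in $K$. Let $\F$ be given by Proposition~\ref{prop:split}. Partition $[r]$ into blocks $P_1,\dots,P_L$ of size $N_1$ and a block $J$ of size $N_2$.

\subsection{Matching the Tags}

For a set $S$ of slots, let $S\cdot q$ be the content equal to $q$ on $S$ and to $q_*$ elsewhere. Put
\[ \Theta(S)=\big(\alpha(S\cdot q)\big)_{q\in\Sigma}, \]
which has length at most $K\Lambda$.

Let $S$ be a uniform subset of $P_l$. Apply Lemma~\ref{lem:over} to uniform bits indexed by $P_l\cup\{0\}$, using the symmetry of $\alpha$. It shows that the laws of $\Theta(S\cup\{0\})$ and $\Theta(S)$ given $\F$ have expected distance at most $4\sqrt{K\Lambda/N_1}\le\delta$. We can therefore choose $S_l,S_l'\subseteq P_l$, each exactly uniform given $\F$, with
\begin{equation}\label{eq:twin}
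\Pr\big[\Theta(S_l\cup\{0\})\ne\Theta(S'_l)\big]\le\delta.
\end{equation}
The coupling is chosen by a fixed rule from the restriction of $\Theta$ to subsets of $P_l\cup\{0\}$. Given $\F$, the $L$ pairs are independent.

Independently of all this, draw $q_1,\dots,q_L\sim Q$ and $Y\sim Q^J$. Let $\zeta\in\Sigma^{[r]}$ equal $S'_l\cdot q_l$ on each $P_l$, and $Y$ on $J$. Let $\zeta_l$ be obtained from $\zeta$ by writing $S_l\cdot q_l$ on $P_l$ instead.

Each of the contents $(q_*,\zeta)$ and $(q_l,\zeta_l)$, taken by itself, is independent of $\F$. So Proposition~\ref{prop:split} applies to each of them. In particular, writing $A_l=A(q_l,\zeta_l)$,
\begin{equation}\label{eq:pay}
\E\,\pay\big(q_l,H(q_l,\zeta_l),A_l\big)\ge\adv-1/K-\delta.
\end{equation}

\begin{lemma}\label{lem:tags}
For every $l$, $\Pr[H(q_l,\zeta_l)\ne H(q_*,\zeta)]\le3\delta$.
\end{lemma}

\begin{proof}
The two contents agree outside $P_l\cup\{0\}$. On this set they are $(S_l\cup\{0\})\cdot q_l$ and $S_l'\cdot q_l$. By \eqref{eq:twin}, these have the same summary $\alpha$ except with probability $\delta$. Apply item 3 of Proposition~\ref{prop:split} to each content.
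\end{proof}

\subsection{Strategy for a Single Copy of the Game}

Let $\Pi_l$ consist of $\F$, all the pairs $(S_k,S'_k)$, and the questions $q_k$ for $k\ne l$. It is independent of $q_l$. Put
\[ \tau_l=\big(A_1,\dots,A_{l-1},H(q_*,\zeta)\big). \]
We need two lemmas. The first says that $\tau_l$ lets the players predict $A_l$ locally. The second says that $\tau_l$ can be sampled without knowing $q_l$.

\begin{lemma}\label{lem:predict}
There are $l\in[L]$ and functions $\Gamma^1,\Gamma^2,\Gamma^3$ such that, except with probability $1/K$,
\[ A_l^j=\Gamma^j(\Pi_l,q_l^j,A^j_1,\dots,A^j_{l-1})\qquad\text{for }j=1,2,3. \]
\end{lemma}

\begin{lemma}\label{lem:hide}
For every $l$ there is a distribution $\nu$, determined by $\Pi_l$, such that
\[ \E\,\Delta\big(\Law(\tau_l\mid\Pi_l,q_l),\ \nu\big)\le\delta. \]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
Fix $l$ from Lemma~\ref{lem:predict}. The following is a strategy for $\mc G$ with shared randomness.
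\begin{enumerate}
\item The players publicly sample $\Pi_l$, and then $(\tilde A_1,\dots,\tilde A_{l-1},\tilde H)\sim\nu$.
\item On question $q^j$, player $j$ answers $\tilde a^j=\Gamma^j(\Pi_l,q^j,\tilde A^j_1,\dots,\tilde A^j_{l-1})$.
\end{enumerate}
Once the shared randomness is fixed, $g(\tilde H)$ is a nonnegative constant, and the players win with probability at most $\val(\mc G)$. Hence $\E\,\pay(q,\tilde H,\tilde a)\le0$.

On the other hand, Lemmas~\ref{lem:tags}, \ref{lem:predict} and~\ref{lem:hide} show that the law of $(q,\tilde H,\tilde a)$ is within $4\delta+1/K$ of the law of $(q_l,H(q_l,\zeta_l),A_l)$. The payoff lies in $[-1,1]$, so \eqref{eq:pay} gives
\[ \adv\le\frac1K+\delta+2\Big(4\delta+\frac1K\Big)\le\frac4K.\qedhere \]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:predict}]
Let $\Pi=(\Pi_l,q_l)$, which is the same for all $l$ and is independent of $Y$. Apply item 4 of Proposition~\ref{prop:split} with $P=P_1\cup\dots\cup P_L$. It shows that each $A_l$ agrees with a function of $\Pi$ and $\alpha'(\zeta|_J)$, except with probability $\delta$. The summary $\alpha'(\zeta|_J)$ is the same for all $l$. By the chain rule and Fano's inequality, for each $j$,
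\[ \sum_{l=1}^L\Ent(A_l^j\mid A^j_{<l},\Pi)\le\Lambda+\sum_{l=1}^L\Ent\big(A_l^j\mid\alpha'(\zeta|_J),\Pi\big)\le\Lambda+\frac L{6K}=\frac L{3K}. \]
So some $l$ satisfies $\sum_j\Ent(A_l^j\mid A^j_{<l},\Pi)\le1/K$.

Predict $A_l^j$ by its most likely value given $(A^j_{<l},\Pi)$. The error probability is at most the conditional entropy. By locality, $(A_1^j,\dots,A_l^j)$ is a function of $(\Pi_l,q_l^j,Y)$. Its law given $\Pi$, and hence the predictor, therefore depends on $q_l$ only through $q_l^j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hide}]
The contents $\zeta,\zeta_1,\dots,\zeta_{l-1}$ all agree on $P_l\cup J$. So $\tau_l=G(S_l'\cdot q_l,Y)$, for a function $G$ on $\Sigma^{P_l\cup J}$ of length at most $3KL$. This function is determined by $\F$ and the triples $(S_k,S_k',q_k)$ for $k\ne l$.

The law of $G$ is invariant under permutations of $P_l\cup J$. Indeed, the law of $\F$ is invariant, and these permutations fix the restrictions of $\Theta$ from which the other pairs were drawn. Moreover, $(S_l',q_l)$ is independent of $G$, since $S_l'$ is uniform given $\F$ and the other pairs.

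Let $\nu$ be the law of the value of $G$ on a $Q$-random input. Fix $(S_l',q_l)$ and apply Lemma~\ref{lem:over}. The expected distance is at most $N_1K\sqrt{3KL/N_2}\le\delta$.
\end{proof}

\subsection{Proofs of the Main Theorems}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:cond}]
Call a question \emph{light} if its probability is less than $\eps/(4M)$. Partition the other questions into linked components, and let each light question form a class of its own. Let $v(\kappa)$ be the value of $\mc G$ conditioned on $\kappa$ when $\kappa$ is a component, and let $v(\kappa)=1$ for a light class.

Distinct components give each player disjoint sets of questions, so their optimal strategies can be combined. Writing $\kappa_i$ for the class of $X_i$, we get $\E\,v(\kappa_i)\le\val(\mc G)+\eps/4$. The $\kappa_i$ are independent and $g\in[0,1]$, so
\[ \adv\le\E\Big[g(h(X))\cdot\frac1n\sum_i\big(V(X_i,a_i(X))-v(\kappa_i)\big)\Big]+\frac\eps4+\frac1{\sqrt n}. \]

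Condition on all the $\kappa_i$. Light coordinates contribute at most zero to the first term. For a component $\kappa$ occurring in $n_\kappa$ coordinates, fix the questions in all other coordinates. What remains is a tagged strategy for $n_\kappa$ copies of the conditioned game. It satisfies the standing assumptions with $K=\lceil16Ms\ell/\eps\rceil$.

Let $n_0=\mathrm{poly}(K)$ be the threshold in Proposition~\ref{prop:core}. The component contributes at most $(n_\kappa/n)\cdot\eps/4$ if $n_\kappa\ge n_0$, and at most $n_0/n$ otherwise. Altogether,
\[ \adv\le\frac\eps2+\frac{Mn_0}n+\frac1{\sqrt n}, \]
which is at most $\eps$ when $C$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that the strategy is deterministic. Put $c=1/(4C)$ and $\delta=2Ms/(\eps n^c)$. The claimed bound is $3\delta/\eps$, so we may assume $\delta<1$. Let $W$ be the fraction of coordinates won, and let $p=\Pr[W\ge\val(\mc G)+\eps]$.

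Sample $t=\lceil2\eps^{-2}\ln(1/\delta)\rceil$ independent uniform coordinates. Let each player's tag be their questions and answers in these coordinates, which has length at most $\ell=2tMs$. Let $g$ indicate that at least a $\val(\mc G)+\eps/2$ fraction of the sampled coordinates are won.

Fix $X$. By Hoeffding's inequality, $g=1$ with probability at least $1-\delta$ if $W\ge\val(\mc G)+\eps$, and with probability at most $\delta$ if $W\le\val(\mc G)$. Hence
\[ \E\big[g\cdot(W-\val(\mc G))\big]\ge\eps p-2\delta. \]
The left side is the advantage, averaged over the sample. Since $t\le3/(\eps^2\delta)$, we have
\[ (2Ms\ell/\delta)^C\le\big(2Ms/(\eps\delta)\big)^{4C}=n. \]
So Theorem~\ref{thm:cond} bounds the advantage by $\delta$ for every sample, and $p\le3\delta/\eps$.
\end{proof}

\end{document}
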